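\documentclass[12pt,oneside,reqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb,mathrsfs,enumitem,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\QQ}{\mathbb Q}\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\Af}{\mathbb A_f}
\newcommand{\cD}{\mathcal D}\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}\newcommand{\cC}{\mathcal C}
\newcommand{\sF}{\mathscr F}\newcommand{\ee}{\mathbf e}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spin}{Spin}\DeclareMathOperator{\SO}{SO}
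\DeclareMathOperator{\Supp}{Supp}

\title{Special divisors and morphisms of orthogonal modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X$ be an orthogonal modular variety of sufficiently large dimension $n$, at any congruence level. We prove that every nonconstant morphism from $X$ to a quasi-projective variety has image of dimension greater than $n-24\sqrt n$. Two results of independent interest enter the proof. The first extends the theorem of Li--Ye on Picard groups of Baily--Borel compactifications to divisors that pass through the cusps. The second bounds the volume of an arrangement of special divisors by the dimension of its smallest intersection, uniformly in the level.
\end{abstract}
\maketitle

\section{Introduction}

Let $L$ be an even lattice of signature $(n,2)$, let $\cD$ be its type IV domain, and let $X=\Gamma\backslash\cD$ for a congruence subgroup $\Gamma\subseteq\mathrm O^+(L)$. The variety $X$ and its Baily--Borel compactification $\overline X$ have very different divisors. The Picard number of $X$ is unbounded as $\Gamma$ varies, and special divisors account for it \cite{BLMM17}. By contrast, Li--Ye \cite{LY26}, extending \cite{HLMY}, proved that $\Pic(\overline X)_\QQ$ is spanned by the Hodge class when $n\geq10$.

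It follows that every nonconstant morphism from $\overline X$ to a projective variety is finite. A morphism from $X$, however, need not extend to $\overline X$. This leads to two questions:
\begin{enumerate}[label=\textup{(\Roman*)}]
\item How large can the general fibre of a nonconstant morphism from $X$ be?
\item What replaces Picard rank one for divisors that are not Cartier at the cusps?
\end{enumerate}

Mok's metric rigidity \cite{Mok87} gives strong answers to (I) under curvature assumptions on the target, but these exclude projective space. For arbitrary targets the analogous problem for $\overline{\mathcal M}_g$ was solved in \cite{GKM02}. We know of no published bound for $X$. In this paper, we answer (I) asymptotically and (II) outside a bounded range of ranks.

\subsection{Morphisms of orthogonal modular varieties}

\begin{theorem}\label{thm:main}
There is an absolute constant $n_0$ with the following property. Let $L$ have signature $(n,2)$ with $n\geq n_0$, and let $\Gamma\subseteq\mathrm O^+(L)$ be any congruence subgroup. Every nonconstant morphism $f$ from $X=\Gamma\backslash\cD$ to a quasi-projective variety satisfies
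\[
\dim\overline{f(X)}>n-24\sqrt n .
\]
\end{theorem}

In particular, any collection of at most $n-24\sqrt n$ linearly equivalent nonzero effective divisors has a common point in the open variety $X$.

\begin{remark}
Some condition on $n$ is needed even to exclude maps onto curves. The Siegel threefold of level two is an open subset of $\overline{\mathcal M}_{0,6}$, so it maps onto $\PP^1$. Our constant $n_0$ is large, and we make no claim for the moduli spaces of K3 surfaces.
\end{remark}

\begin{question}
Can $24\sqrt n$ be replaced by an absolute constant?
\end{question}

We do not settle this. The loss of $\sqrt n$ occurs only in Section~\ref{sec:final}.

\subsection{Divisors of small boundary rank}

At each zero-dimensional cusp, a multiple of an effective divisor $H$ is cut out by a Fourier series. The \emph{boundary rank} of $H$ is the largest dimension of a bounded face of the Newton polyhedra of these series (Definition~\ref{def:rank}). The \emph{depth} of a combination of special divisors is the largest codimension of a nonempty intersection of its hyperplanes in $\cD$. Write $\lambda$ for the Hodge class.

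\begin{theorem}\label{thm:structure}
There is an absolute constant $\kappa_1$ with the following property. If $H$ is an effective divisor on $X$ of boundary rank $\delta\leq n-\kappa_1$, then on a congruence cover of $X$ we have
\[
H\sim_\QQ c\lambda+D,
\]
where $c\in\QQ$ and $D$ is a rational combination of special divisors of depth at most $\delta$.
\end{theorem}

For $\delta=0$ we get $D=0$. This case amounts to the theorem of Li--Ye, which is an input to the proof. The bound on the depth is useful because of the next result.

\begin{theorem}\label{thm:volume-intro}
There is an absolute constant $\kappa_0$ with the following property. Let $\Gamma$ be neat, and let $D$ be a reduced special divisor on $X$ of depth at most $n-\kappa$, where $\kappa\geq\kappa_0$. Then
\[
D\cdot\lambda^{n-1}\leq\kappa^{-\kappa/8}\,\lambda^n .
\]
\end{theorem}

\subsection{Idea of the proof}
\begin{itemize}
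\item For Theorem~\ref{thm:volume-intro}, we study the distribution of the inner product of two special vectors, in the spirit of the second moment method of Rogers \cite{Rog55}. A Fourier positivity argument, related to that of Cohn--Elkies \cite{CE03}, shows that this distribution is almost uniform. Hence the volume barely drops when the arrangement is restricted to one of its members. It must nevertheless reach zero after at most $n-\kappa$ restrictions.

\item For Theorem~\ref{thm:structure}, we define the Newton polyhedra using the local Borcherds products of \cite{BF01}. Such polyhedra were used for modular forms by Poor--Yuen \cite{PY00}, and their normal fans are of the kind studied by Looijenga \cite{Loo03}. The volume bound forces each normal fan to be a hyperplane arrangement. We then glue the arrangements at the different cusps by inverting an adelic Radon transform. The compatibility needed is a Cavalieri condition; see \cite{Wan15} for its classical form over local fields.

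\item For Theorem~\ref{thm:main}, a morphism to $\PP^d$ gives a divisor $H$ of boundary rank at most $d$. We write $H\sim_\QQ c\lambda+D$ and restrict the relation $H^{d+1}=0$ to the strata of $D$. The resulting inequalities require those strata to have more volume than is available.
\end{itemize}

\subsection{Organization of the paper}
Section~\ref{sec:prelim} collects notation and known results. Section~\ref{sec:volume} proves the volume estimates, and Section~\ref{sec:newton} introduces the Newton polyhedra. Theorems~\ref{thm:structure} and~\ref{thm:main} are proved in Sections~\ref{sec:structure} and~\ref{sec:final}.

\subsection*{Conventions}
Varieties are complex. Our quadratic forms have the opposite sign to those of \cite{LY26}, so special vectors are positive. We put $q(x)=(x,x)/2$ and $\ee(t)=e^{2\pi it}$. The finite adeles $\Af$ carry the Haar measure with $\vol(\widehat\ZZ)=1$. The letter $C$ and all implied constants are absolute.

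\section{Preliminary}\label{sec:prelim}

\subsection{Orthogonal modular varieties}

Put $V=L\otimes\QQ$. The domain $\cD$ is a component of
\[
\{[w]\in\PP(V_\CC):(w,w)=0,\ (w,\bar w)<0\},
\]
and $\lambda$ is the tautological bundle. The variety $\overline X$ is normal and projective, $\lambda$ is ample on it, and $\dim(\overline X\setminus X)\leq1$. For a positive definite subspace $U\subset V$, put $\cD_U=\cD\cap U^\perp$. If $\Gamma$ is neat, the stabilizer $\Gamma_U$ fixes $U$ pointwise, and we write $X_U=\Gamma_U\backslash\cD_U$. The images of the $X_U$ with $\dim U=1$ are the irreducible special divisors.

\begin{theorem}[{\cite{BLMM17}, \cite[\S5]{LY26}}]\label{thm:input}
Let $n\geq10$, and let $\Gamma$ be a congruence subgroup.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\Pic(\overline X)_\QQ=\QQ\lambda$.
\item There is a neat congruence subgroup $\Gamma'\subset\Gamma$ such that $\Pic(\Gamma'\backslash\cD)_\QQ$ is spanned by $\lambda$ and special divisors.
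\end{enumerate}
\end{theorem}

\subsection{Arrangements}

Let $E$ be a rational quadratic space of large dimension $N$ and signature $(N-2,2)$ or $(N-4,4)$. Let $\Gamma$ be a neat congruence subgroup of $G=\SO(E_\RR)^\circ$.

\begin{definition}
An \emph{arrangement} $\cS$ is a finite union of $\Gamma$-orbits of positive lines in $E$. A \emph{flat} is a positive definite subspace $U$ spanned by members of $\cS$. Its \emph{rank} is $\dim U$, and $|U|_\cS$ is the number of members it contains. The \emph{depth} of $\cS$ is the largest rank of a flat.

We write $U'\succ U$ if $U'\supset U$ are flats whose ranks differ by one. The \emph{link} $\cS_U$ is the arrangement of the lines $U'\cap U^\perp$, $U'\succ U$, in $U^\perp$, for the group $\Gamma_U$.
\end{definition}

Let $\vol(U)$ be the covolume of $\Gamma_U$ in $\SO(U^\perp_\RR)^\circ$. Here the Haar measure comes from the invariant form that gives the compact real form mass one. Sums over flats always run over orbit representatives. Put
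\[
v(\cS)=\sum_{x\in\cS}\vol(x)/\vol(0).
\]
For $E=V$, the proportionality theorem \cite{Mum77} gives $\int_{X_U}\lambda^{n-\dim U}=2\vol(U)$, since quadrics have degree two. Thus $v(\cS)=D\cdot\lambda^{n-1}/\lambda^n$ for the reduced divisor $D$ defined by $\cS$.

\subsection{Adelic description}\label{subsec:adelic}

For any rational quadratic space $E$ of dimension $N\geq8$, put $E_f=E\otimes\Af$ and
\[
\Omega(E)=\coprod_t\Omega_t,\qquad\Omega_t=\{x\in E_f:q(x)=t\},
\]
where $t$ runs over squarefree positive integers. Every positive line of $E$ has exactly two generators in $\Omega(E)$. Let $\sF(E)$ be the space of locally constant, compactly supported functions on $\Omega(E)$.

Suppose that $E$ and the complements $x^\perp$ of positive vectors are indefinite. Strong approximation for $\Spin(E)$ and $\Spin(x^\perp)$ then identifies $\sF(E)$ with the functions on $E\cap\Omega(E)$ that are invariant under a congruence subgroup and supported on finitely many orbits. In particular, arrangements correspond to compact open sets $S=-S$ in $\Omega(E)$.

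Let $\mathsf m$ be the measure $dx/dq$ on $\Omega_t$, multiplied by the total mass of $dx/dq$ on the sphere $q=t$ in Euclidean $N$-space. Here each $dx$ is self-dual, so $\mathsf m$ depends only on $E_f$. We use the Siegel--Weil formula \cite{Wei65} for one and two vectors. It holds for spin groups, whose Tamagawa numbers are one. For one vector it gives the following.
\begin{itemize}
\item If $S$ corresponds to an arrangement $\cS$, then $\mathsf m(S)=2v(\cS)$.
\item If $E$ is positive definite, then $\mathsf m(S)$ is the mean cardinality of
\[
S(g)=\{x\in E:g^{-1}x\in S\},\qquad g\in\Spin(E)(\Af).
\]
\end{itemize}

For two vectors, fix an arrangement $\cS$ and put $v=v(\cS)$. Let $\cS^1$ be the set of points of $\mathcal H=\{x\in E_\RR:(x,x)=1\}$ on the lines of $\cS$. Give $\mathcal H$ the measure $d\sigma=\omega^{-1}dx/dq$, where $\omega$ is the area of the unit sphere in $\RR^N$. For a function $F$ on $\mathcal H^2$, let $k_F$ be the density of the image of $F\,d\sigma\,d\sigma$ under the inner product. With the probability measure on $\Gamma\backslash G$, the formula reads
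\begin{equation}\label{eq:second-moment}
\int_{\Gamma\backslash G}\sum_{\substack{x,y\in\cS^1\\y\neq\pm x}}F(g^{-1}x,g^{-1}y)\,dg=\int_\RR k_F\,d\mu,
\qquad
\mu=\sum_{t,t'}\sum_{b\in\QQ}\frac{c_{tt'}(b)}{\sqrt{4tt'}}\,\delta_{b/\sqrt{4tt'}} .
\end{equation}
Here $c_{tt'}$ is the density of the inner product on $(S\cap\Omega_t)\times(S\cap\Omega_{t'})$ for $\mathsf m\otimes\mathsf m$. It is a uniformly convergent product of local densities, so it is continuous with compact support on $\Af$. Consequently $\mu$ is bounded on unit intervals and has mean density $4v^2$.

Let $h(\beta)=c_N(1-\beta^2)_+^{(N-3)/2}$ be the probability density of a coordinate on the unit sphere; note that $c_N\leq\sqrt N$. Unfolding the left side of \eqref{eq:second-moment} over the pairs that span positive planes gives
\begin{equation}\label{eq:planes}
h\,\mu=\sum_{\operatorname{rk}U=2}\frac{\vol(U)}{\vol(0)}\sum_{\substack{x,y\in\cS^1\cap U_\RR\\y\neq\pm x}}\delta_{(x,y)} .
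\end{equation}

\section{Volumes of arrangements}\label{sec:volume}

We show that $\mu$ is close to $4v^2$ times Lebesgue measure, with an error independent of $E$ and $\Gamma$. All the volume estimates follow from this.

\subsection{The distribution of inner products}

Put $\|\mu\|=\int(1+\beta^2)^{-1}d\mu<\infty$ and $\varepsilon_N=N^{-N/7}$.

\begin{proposition}\label{prop:pair}
If $N$ exceeds an absolute constant, then
\[
\|\mu\|\leq C(v^2+\varepsilon_Nv),\qquad\int h\,d\mu=4v^2+O(N^{-2}v^2+\varepsilon_Nv).
\]
\end{proposition}

\begin{proof}
For a function on $\RR$, put $\|f\|=\sup(1+\beta^2)|f(\beta)|$. Then $\|f\|\leq\|\hat f\|_1+\|\hat f''\|_1$.

\emph{Step 1: a positive measure.}
Write $E_\RR=E_0\perp\langle e,e^*\rangle$, with $e,e^*$ isotropic and $(e,e^*)=1$. The space $E_0$ is indefinite of dimension $m=N-2$. A point $x\in\mathcal H$ with $\rho=(x,e)>0$ is determined by $\rho$ and its component $\rho p\in E_0$. In these coordinates,
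\[
d\sigma=\omega^{-1}\rho^m\,dp\,d^\times\!\rho,\qquad
(x,x')=\theta-\rho\rho'q(p-p'),\qquad
\theta=\tfrac12(\rho/\rho'+\rho'/\rho).
\]
Fix a smooth $\eta\geq0$ supported on $|\log\rho|\leq N^{-20}$, with $\int\eta\,d^\times\!\rho=1$ and $\eta=O(N^{20})$. For Schwartz functions $\psi$ on $E_0$, consider $\phi(x)=\eta(\rho)\rho^{-m/2}\psi(p)$.

Let $g$ be the density of the image of $|\hat\psi(\zeta)|^2d\zeta$ under $q$. Every $g=|g_1|^2$ with $g_1$ a Schwartz function on $\RR$ arises in this way. Indeed, write $q(\zeta)=\zeta_1\zeta_2+q(\zeta')$ and take
\[
\hat\psi=g_1(q(\zeta))\,|\zeta_1|^{1/2}\chi(\zeta_1,\zeta'),
\]
where $\chi$ is smooth, compactly supported in $\zeta_1\neq0$, and of $L^2$-norm one.

The Fourier transform of a complex Gaussian gives
\[
\iint\psi(p)\overline{\psi(p')}\,\ee(\xi q(p-p'))\,dp\,dp'=\gamma^{\operatorname{sgn}\xi}|\xi|^{-m/2}\hat g(1/\xi)
\]
for an eighth root of unity $\gamma$. For any Schwartz function $g$, let $g^\sharp$ be the function whose Fourier transform is the right side. Put
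\[
Tf(\beta)=\iint\eta(\rho)\eta(\rho')(\rho\rho')^{m/2-1}f\Bigl(\frac{\beta-\theta}{\rho\rho'}\Bigr)\,d^\times\!\rho\,d^\times\!\rho' .
\]
Then $\|Tf\|\leq C\|f\|$, and comparison of Fourier transforms gives $k_{\phi\otimes\bar\phi}=\omega^{-2}Tg^\sharp$. By \eqref{eq:second-moment}, the mean square over $\Gamma\backslash G$ of the sum of $\phi$ over the translates of $\cS^1$ equals $\omega^{-2}\Pi(g)$, where
\begin{equation}\label{eq:Pi}
\Pi(g)=2v\omega\int\eta^2\,d^\times\!\rho\int g+\int Tg^\sharp\,d\mu .
\end{equation}
The first term comes from the diagonal $y=x$. Formula \eqref{eq:Pi} defines a tempered distribution that is nonnegative on every $|g_1|^2$. Hence $\Pi$ is a positive measure.

\emph{Step 2: a bound for $\Pi$.}
Fix a Schwartz function $g_0\geq0$ such that $g_0\geq1$ on $[-1,1]$ and $\hat g_0$ is supported in $[-1,1]$. Take $g(s)=g_0((s-b)/N)$. The Fourier transform of $g^\sharp$ is supported on $|\xi|\geq N$, so
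\[
\|g^\sharp\|\leq N^{O(1)}N^{-N/2}(1+b^2).
\]
Stirling's formula gives $N^{-N/2}\leq\omega\leq(18/N)^{N/2}$ for large $N$. Therefore
\begin{equation}\label{eq:Pi-bound}
\Pi([b-1,b+1])\leq N^{O(1)}(18/N)^{N/2}(1+b^2)(v+\|\mu\|).
\end{equation}

\emph{Step 3: low frequencies.}
Put $Y=N^{2/3}$. Let $f$ be a function such that $\hat f$ is supported in $[-Y,Y]$ and smooth away from $0$. Assume that $\|f\|$, $\|(1+|\beta|)f'\|$ and $\sup|(\xi\partial_\xi)^j\hat f|$, for $0\leq j\leq4$, are at most $N^{10}$. We claim that
\begin{equation}\label{eq:low}
\int f\,d\mu=4v^2\int f+O\bigl(N^{-2}(\|\mu\|+v^2)+\varepsilon_Nv\bigr).
\end{equation}
Put $f_1(\beta)=f(\beta+1)$. The choice of $\eta$ gives $\|Tf_1-f\|=O(N^{-9})$, so we may replace $f$ by $Tf_1$ in \eqref{eq:low}.

Fix a smooth cutoff $\chi_0$ supported in $[-1,1]$ and equal to one near $0$. For $a>0$ write $f_1=f_2+f_3$, where $\hat f_2(\xi)=\hat f_1(\xi)\chi_0(\xi/a)$. Since $\mu$ is bounded on unit intervals and has mean $4v^2$,
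\[
\lim_{a\to0}\int Tf_2\,d\mu=4v^2\int Tf_1 .
\]
Moreover, $f_3=g^\sharp$ for the Schwartz function $g$ with
\[
\hat g(\tau)=\gamma^{-\operatorname{sgn}\tau}|\tau|^{-m/2}\hat f_3(1/\tau).
\]
This vanishes for $|\tau|<1/Y$, so $\int g=0$. Four integrations by parts give $|g(s)|\leq N^{O(1)}Y^{N/2}(1+s^4)^{-1}$, uniformly in $a$. By \eqref{eq:Pi} and \eqref{eq:Pi-bound},
\[
\Bigl|\int Tf_3\,d\mu\Bigr|=|\Pi(g)|\leq N^{O(1)}(18Y/N)^{N/2}(v+\|\mu\|)\leq\varepsilon_N(v+\|\mu\|).
\]
This proves \eqref{eq:low}.

\emph{Step 4: conclusion.}
Apply \eqref{eq:low} to the convolution of $(1+\beta^2)^{-1}$ with $g_0$. This function is at least a constant multiple of $(1+\beta^2)^{-1}$. Absorbing the term $N^{-2}\|\mu\|$ gives the first assertion.

For fixed $i,j$ we have $\|(\beta^ih)^{(j)}\|_1=O_{i,j}(N^{j/2})$, and hence $\hat h^{(i)}(\xi)=O_{i,j}((\sqrt N/|\xi|)^j)$. The function $f$ with $\hat f(\xi)=\hat h(\xi)\chi_0(\xi/Y)$ therefore satisfies $\|h-f\|=O(N^{-2})$ and $\int f=1$. Applying \eqref{eq:low} to it gives the second assertion.
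\end{proof}

Among $l\geq2$ lines in a Euclidean plane, two make an angle at most $\pi/l$. Thus \eqref{eq:planes} and Proposition~\ref{prop:pair} give
\begin{equation}\label{eq:rich}
\sum_{\operatorname{rk}U=2,\ |U|_\cS\geq l}\frac{\vol(U)}{\vol(0)}\leq C\sqrt N\,(v^2+\varepsilon_Nv)\sin^{N-3}(\pi/l).
\end{equation}

\subsection{Depth and volume}

The next result contains Theorem~\ref{thm:volume-intro}.

\begin{theorem}\label{thm:volume}
There is an absolute constant $\kappa_0\geq10$ such that every arrangement of depth at most $N-\kappa$, with $\kappa\geq\kappa_0$, satisfies $v(\cS)\leq\kappa^{-\kappa/8}$.
\end{theorem}

\begin{proof}
Write $l_U=|U|_\cS$ for flats of rank two. By \eqref{eq:planes} and double counting,
\[
\sum_Ul_U(l_U-1)\vol(U)=\frac{\vol(0)}4\int h\,d\mu,\qquad
\sum_Ul_U\vol(U)=\sum_{x\in\cS}\vol(x)\,v(\cS_x).
\]
The two sums on the left differ only in the terms with $l_U\geq3$. By \eqref{eq:rich}, these contribute $O(N^{-2}(v^2+\varepsilon_Nv))\vol(0)$. If $\cS$ is nonempty, Proposition~\ref{prop:pair} therefore gives a line $x\in\cS$ with
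\[
v(\cS_x)\geq(1-CN^{-2})\,v(\cS)-C\varepsilon_N .
\]
Passing to the link lowers the dimension by one and the depth by at least one. We repeat this until the link is empty; the dimension never falls below $\kappa$. Hence
\[
v(\cS)\leq C\sum_{j\geq\kappa}\varepsilon_j\leq\kappa^{-\kappa/8}.\qedhere
\]
\end{proof}

The hypothesis, with the same $\kappa$, is inherited by all links and subarrangements. We need two consequences. The first concerns definite spaces.

\begin{corollary}\label{cor:independence}
Let $W$ be positive definite of dimension $w\geq\kappa_0$, let $l\in\{1,2\}$, and let $b\in\sF(W)$ satisfy $b(-x)=(-1)^lb(x)$. Put $S=\Supp b$. Suppose that, for every $g\in\Spin(W)(\Af)$,
\[
\dim\langle S(g)\rangle\leq w-\kappa_0,\qquad\sum_{x\in S(g)}b(g^{-1}x)\,x^{\otimes l}=0 .
\]
Then $b=0$.
\end{corollary}

\begin{proof}
Suppose not. After translating $b$, we may assume that $b(x_0)\neq0$ for some $x_0\in W$. Put $W_1=x_0^\perp$. Let $S_1\subset\Omega(W_1)$ consist of the $x$ for which $\QQ x_0+\QQ^\times x$ meets $S$. This set is compact and open, because $(S,x_0)$ contains only finitely many rational numbers. Each $S_1(g)$ spans a space of dimension at most $w-1-\kappa_0$.

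The space $W_1$ contains a sum of four squares, and this form is isometric to its negative over $\Af$. So there is a rational space $E$ of signature $(w-5,4)$ with $E_f\simeq W_{1,f}$, and $S_1$ defines an arrangement in $E$. By the theorems of Hasse--Minkowski and Witt, any tuple in $E$ spanning a positive subspace of codimension at least three is $\Spin(W_1)(\Af)$-conjugate to a tuple in $W_1$. The arrangement thus has depth at most $w-1-\kappa_0$.

Theorem~\ref{thm:volume} gives $\mathsf m(S_1)<1$. Hence $S_1(g)$ is empty for some $g\in\Spin(W_1)(\Af)$. For this $g$ we have $S(g)=\{\pm x_0\}$, and the relation reads $2b(x_0)x_0^{\otimes l}=0$. This is a contradiction.
\end{proof}

\subsection{Flats containing many lines}

The second consequence uses the following combinatorial theorem.

\begin{theorem}[Dadush--Eisenbrand--Pinchasi--Rothvoss--Singer \cite{DEPRS}]\label{thm:matroid}
A simple complex-representable matroid of rank $j$ with no $(l+1)$-point line as a minor has at most $Cj^4l$ elements.
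\end{theorem}

In our terms, a flat $U_1$ of rank $j\geq2$ has a subflat $U_0$ of rank $j-2$ such that $U_1$ contains at least $|U_1|_\cS/(Cj^4)$ lines of the link $\cS_{U_0}$.

\begin{proposition}\label{prop:moments}
Let $\cS$ have depth at most $N-\kappa$, with $\kappa\geq\kappa_0$, and put $u=\kappa^{-\kappa/8}$. Let $\cT\subset\cS$ be a subarrangement, let $r\geq2$, and let $1\leq P\leq N-r-3$. Summing over the flats $U$ of $\cS$ of rank $r$, we have
\[
\sum_U\vol(U)\,|U|_\cT^{\,P}\leq(Cr)^{4N}u^{r-2}\,v(\cT)\vol(0).
\]
\end{proposition}

\begin{proof}
Group the flats $U$ by the span $U_1$ of the lines of $\cT$ that they contain, and let $j=\dim U_1$. By Theorem~\ref{thm:volume}, applied to successive links, the flats of rank $r$ containing $U_1$ have total volume at most $u^{r-j}\vol(U_1)$. The terms with $j=1$ thus contribute at most $u^{r-1}v(\cT)\vol(0)$.

Let $j\geq2$. For a flat $U_0$ of $\cT$ of rank $j-2$, the link $\cT_{U_0}$ lies in a space of dimension $N-j+2\geq P+5$ and has volume at most one. Theorem~\ref{thm:matroid} and \eqref{eq:rich} give
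\begin{align*}
\sum_{\operatorname{rk}U_1=j}\vol(U_1)|U_1|_\cT^{\,P}
&\leq(Cj^4)^P\,C\sqrt N\,\sum_{l\geq2}l^P(\pi/l)^{N-j-1}\sum_{U_0}\vol(U_0)\,v(\cT_{U_0})\\
&\leq(Cr)^{4N}\sum_{U_0}\vol(U_0)\,v(\cT_{U_0}).
\end{align*}
The last sum is at most the sum of the volumes of the top members of all chains $0\prec\cdots\prec U'$ of flats of $\cT$ of length $j-1$. This is at most $u^{j-2}v(\cT)\vol(0)$. Multiply by $u^{r-j}$ and sum over $j$.
\end{proof}

\section{Newton polyhedra at the cusps}\label{sec:newton}

We return to $X=\Gamma\backslash\cD$ with $n\geq10$. Theorems~\ref{thm:main} and~\ref{thm:structure} allow us to shrink $\Gamma$, so we replace it by the subgroup of Theorem~\ref{thm:input}(2).

\subsection{Local products}

Let $e\in V$ be a nonzero isotropic vector, and put $M=e^\perp/e$. Choose an isotropic $e^*\in V$ with $(e,e^*)=1$. The map $z\mapsto[z+e^*-q(z)e]$ identifies $\cD$ with $M_\RR+i\cC$, where $\cC$ is a component of the negative cone. The stabilizer $\Gamma_e$ acts by rational affine maps and contains a lattice $\Lambda\subset M$ of translations.

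We use the following standard facts; see \cite{AMRT,BF01,Loo03}.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Near the cusp $e$, the variety $X$ is the quotient by $\Gamma_e$ of an open subset of $\cD_R=\{q(\operatorname{Im}z)<-R\}$, with $R$ as large as we wish. For $y\in\cC$, the ray $z+ity$ tends to the cusp as $t\to\infty$.
\item In a given arrangement, only hyperplanes $\cD_x$ with $x\perp e$ meet $\cD_R$ for large $R$. Likewise, near a boundary point belonging to an isotropic plane through $e$, the variety $X$ is the quotient, by a subgroup of $\Gamma_e$, of an open set that meets only such hyperplanes.
\item There is a rational polyhedral cone $\Sigma\subset\overline\cC$ such that the $\Gamma_e$-translates of its interior cover $\cC$.
\end{enumerate}

A combination of special divisors has the form $D=\sum_{\pm x}a(x)\cD_x$ with $a\in\sF(V)$ even. Assume that $a$ is integral. Modulo $\Lambda$, its hyperplanes orthogonal to $e$ have equations $\ee((\nu,z))=\zeta$, with $\nu\in\Lambda^\vee$ primitive of bounded norm and $\zeta$ a root of unity of bounded order. Choose the signs so that $(\nu,y_0)>0$ for a fixed general $y_0\in\cC$, and let $a(\nu,\zeta)$ be the multiplicities. The product
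\[
\Psi_D(z)=\prod_{\nu,\zeta}\bigl(1-\zeta^{-1}\ee((\nu,z))\bigr)^{a(\nu,\zeta)}
\]
converges to a meromorphic function on $\cD$. An element $\gamma\in\Gamma_e$ permutes the factors, except that it reverses finitely many of the $\nu$. Hence
\begin{equation}\label{eq:automorphy}
\Psi_D(\gamma z)=\zeta_\gamma\,\ee((\ell_\gamma,z))\,\Psi_D(z),
\end{equation}
with $\zeta_\gamma$ a root of unity and $\ell_\gamma\in\Lambda^\vee$. Put
\[
\varphi_D(y)=\sum_{\nu,\zeta}a(\nu,\zeta)\min\{0,(\nu,y)\}.
\]

We say that a locally piecewise linear function on $\cC$ has \emph{wall function} $B$ if its distributional Hessian is
\[
-\tfrac12\sum_{x\in M\cap\Omega(M)}B(x)\,\delta((x,y))\,x\otimes x,
\]
where $B$ is even. The wall function of $\varphi_D$ is the \emph{Radon transform}
\begin{equation}\label{eq:radon}
\mathsf Ra(x,e)=\int_{\Af}a(x+se)\,ds .
\end{equation}
Indeed, if $x\equiv r\nu\bmod e$, then $\sum_\zeta a(\nu,\zeta)=\sum_{s\in\QQ/r\ZZ}a(x+se)=|r|\,\mathsf Ra(x,e)$.

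\subsection{Boundary rank}

Let $H$ be an effective divisor on $X$. After replacing it by a multiple, we can write
\[
H=\operatorname{div}F+D_0,
\]
where $D_0$ is an integral combination of special divisors and $F=F_1/F_2$ is a quotient of holomorphic modular forms. By (b), the function $s=F\Psi_{D_0}$ is holomorphic on some $\cD_R$ and has divisor $H$ there. Write $s=\sum_{\ell\in\Lambda^\vee}s(\ell)\ee((\ell,z))$.

Let $\varphi_{F_i}(y)$ be the minimum of $(\ell,y)$ over the Fourier support of $F_i$. Put
\[
\varphi_F=\varphi_{F_1}-\varphi_{F_2},\qquad\varphi=\varphi_F+\varphi_{D_0}.
\]
The function $\varphi_F$ is $\Gamma_e$-invariant, and $\varphi$ is invariant up to linear functions.

\begin{lemma}\label{lem:fan}
We have $\varphi(y)=\min\{(\ell,y):s(\ell)\neq0\}$ on $\cC$. The domains of linearity of $\varphi$ and their faces form a locally finite rational fan with finitely many $\Gamma_e$-orbits of cones.
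\end{lemma}

\begin{proof}
By the Koecher principle, the support of $F_i$ lies in the dual cone of $\Sigma$. Dickson's lemma shows that $\varphi_{F_i}|_\Sigma$ is a minimum of finitely many linear functions. Only finitely many hyperplanes $\nu^\perp$, with $\nu\in\Lambda^\vee$ of bounded norm, meet $\Sigma\cap\cC$. So $\varphi$ has finitely many linear pieces on $\Sigma$.

For general $y$, each of $F_1$, $F_2$ and $\Psi_{D_0}$ is asymptotic to a single monomial on $M_\RR+ity$ as $t\to\infty$, uniformly in the real part. Hence $s$ is asymptotic to a monomial of order $\varphi(y)$. Integration over $M_\RR/\Lambda$ gives the formula for such $y$, and continuity gives it everywhere. Thus $\varphi$ is concave, and (c) gives the last assertion.
\end{proof}

\begin{definition}\label{def:rank}
For $y\in\cC$, let $\Delta_y$ be the convex hull of the finitely many $\ell$ with $s(\ell)\neq0$ and $(\ell,y)=\varphi(y)$. The \emph{boundary rank} of $H$ is the maximum of $\dim\Delta_y$ over all $e$ and $y$.
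\end{definition}

Another choice of $F$ and $D_0$ multiplies $s$ by a unit. By the same proof, this changes $\varphi$ by a function that is both concave and convex, so it only translates the $\Delta_y$. The rank is also unchanged by taking multiples of $H$ or shrinking $\Gamma$.

The cone of the fan with $y$ in its relative interior spans the orthogonal complement of the directions of $\Delta_y$. For small $y'$, the polytope $\Delta_{y+y'}$ is the face of $\Delta_y$ on which $y'$ is minimal.

\begin{proposition}\label{prop:rank}
Let $f:X\to\PP^d$ be a morphism with $d\leq n-3$. Some positive multiple of $f^*\mathcal O(1)$ is represented by an effective divisor of boundary rank at most $d$.
\end{proposition}

\begin{proof}
Raising the coordinates of $f$ to a power, we may assume that $f^*\mathcal O(1)\simeq\lambda^{c_0}(D_0)$. At each cusp, the coordinates give functions $s_0,\dots,s_d$ as above, with the common automorphy factor \eqref{eq:automorphy}. Let $H$ be the divisor of a very general linear combination. At every cusp, its Fourier support is the union of the supports of the $s_i$.

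Let $X'$ be the normalization of the closure of the graph of $f$ in $\overline X\times\PP^d$. Then $\dim(X'\setminus X)\leq d+1\leq n-2$. So a holomorphic section of $f^*\mathcal O(j)$ on the part of $X$ near the cusp extends across the boundary of $X'$. Since $X'\to\overline X$ is proper, this section is bounded by a constant times $(\sum|s_i|)^j$ near the cusp.

Fix $y\in\cC$. Choose $k$ such that the lattice points of $\Delta_y$ are distinct modulo $k\Lambda^\vee$. Split the Fourier series as $s_i=\sum_bs_{i,b}$ according to the classes $b\in\Lambda^\vee/k\Lambda^\vee$. The action of $\Gamma_e$ twisted by \eqref{eq:automorphy} is affine on exponents, so it permutes the $s_{i,b}$ for fixed $i$. Their $j$th elementary symmetric function is therefore a section of $f^*\mathcal O(j)$. Bounding the roots of a polynomial by its coefficients, we find that
\[
|s_{i,b}|\big/\bigl(|s_0|+\dots+|s_d|\bigr)
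\]
is bounded near the cusp.

Evaluate this at $z+ity$, for any $z\in M_\CC$, and let $t\to\infty$. After multiplication by $e^{2\pi t\varphi(y)}$, the function $s_i$ tends to the part $s_i^y(z)$ of its series supported on $\Delta_y$. Some $s_{i,b}$ tends to a nonzero monomial. Hence $s_0^y,\dots,s_d^y$ have no common zero on the torus $M_\CC/\Lambda$.

The same holds for every face of $\Delta_y$, since each is of the form $\Delta_{y+y'}$. Thus the $s_i^y$ are $d+1$ sections, without common zeros, of the ample bundle on the projective toric variety of $\Delta_y$. It follows that $\dim\Delta_y\leq d$.
\end{proof}

\section{Divisors of small boundary rank}\label{sec:structure}

In this section, we prove Theorem~\ref{thm:structure} with $\kappa_1=\kappa_0+2$. We show that $\varphi$ has a wall function at each cusp, and that these functions form the Radon transform of a single special divisor.

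\subsection{The Radon transform}

Let $E$ be a rational quadratic space of dimension at least $10$. A \emph{frame} in $E_f$ is a basis of a totally isotropic free direct summand. Formula \eqref{eq:radon} defines $\mathsf Ra$, for $a\in\sF(E)$, on the space $\mathcal L(E)$ of pairs $(x,e)$ with $x\in\Omega(E)$ and $e\perp x$ a frame of length one. The space $x^\perp$ has Witt index at least three at each prime, so every such $e$ extends to a frame of length three in $x^\perp$.

\begin{lemma}\label{lem:radon}
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Let $I\perp x$ be spanned by a frame of length two. If $\mathsf Ra$ vanishes on all lines in $x+I$, then $a$ vanishes on $x+I$. In particular, $\mathsf R$ is injective.
\item Let $A$ be a function on $\mathcal L(E)$ that is invariant under $x\mapsto x+se$ and under a compact open subgroup $K\subset\Spin(E)(\Af)$. Suppose that, on its support, $q(x)$ takes finitely many values and $x\in\widehat L'+\Af e$ for a fixed lattice $L'$. Suppose also that
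\begin{equation}\label{eq:cavalieri}
\int_{\Af}A(x+se',e)\,ds=\int_{\Af}A(x+se,e')\,ds
\end{equation}
for all frames $(e,e')$ orthogonal to $x$. Then $A=\mathsf Ra$ for some $a\in\sF(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Every character of $I$ is trivial on $\Af e$ for some frame $e\in I$. Hence the Fourier transform of $a|_{x+I}$ vanishes.

(2) Fix $x$ and a submodule $P\simeq\Af^3$ spanned by a frame in $x^\perp$. For a character $\chi$ of $P$ that is trivial on $\Af e$, put
\[
\Phi(\chi,e)=\int_{P/\Af e}A(x+p,e)\chi(p)\,dp .
\]
By \eqref{eq:cavalieri}, two choices $e,e'$ give the same value if they form a frame. For any two choices there is a third that forms a frame with each, because a projective line over a finite field has at least three points. So $\Phi(\chi)=\Phi(\chi,e)$ is independent of $e$.

We may always take $e$ in the compact set of primitive vectors of $\widehat\ZZ^3$. On the space of such pairs $(\chi,e)$, the function $\Phi$ is locally constant with compact support, and the projection to $\chi$ is proper and surjective. Thus $\Phi$ is a Schwartz function. Its inverse Fourier transform $a_P$ is a function on $x+P$ whose line integrals are given by $A$.

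By the argument in (1), $a_P(x)=a_{P'}(x)$ whenever $P\cap P'$ contains a frame of length two. Any two choices are joined by three such steps. Indeed, at a prime where they differ, choose $p'\in P'\setminus P$ and a plane between $P\cap P'$ and $P\cap p'^\perp$. Replacing $P$ by the span of this plane and $p'$ enlarges its intersection with $P'$. Hence $a(x)=a_P(x)$ is well defined. It is $K$-invariant and satisfies $\mathsf Ra=A$.

It remains to bound the support. If $a(x)\neq0$, then (1) gives $x\in\widehat L'+I$ for every isotropic plane $I\perp x$. For $y$ in the dual of $\widehat L'$, choose $I$ orthogonal to both $x$ and $y$. Then $(x,y)\in\widehat\ZZ$, so $x\in\widehat L'$.
\end{proof}

By uniqueness, $a$ is even and rational if $A$ is.

\subsection{Averages over horospheres}

Let $M'$ be a rational space of signature $(j-1,1)$, with $j\geq10$ and cone $\cC'$. Let $B\in\sF(M')$, let $e'\in M'$ be isotropic and nonzero, and put $W=e'^\perp/e'$. The space $W$ is positive definite, and $b=\mathsf RB(\cdot,e')$ belongs to $\sF(W)$.

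\begin{lemma}\label{lem:horosphere}
Let $\chi$ be a function on $\cC'$ that is invariant under a congruence subgroup.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item If $\chi$ is piecewise constant with gradient $\frac12\sum B(x)\delta((x,y))x$, then $\sum_{x\in W}b(x)x=0$.
\item If $\chi$ has wall function $B$, then $\sum_{x\in W}b(x)\,x\otimes x$ is a scalar endomorphism of $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $e'\in\overline{\cC'}$. Choose an isotropic $e''$ with $(e',e'')=-1$, and put
\[
y(p,\tau)=e''+p+(q(p)+\tau)e',\qquad p\in W_\RR .
\]
A wall $x^\perp$ with $(x,e')\neq0$ contains such a point only if $\tau\leq q(x)/(x,e')^2$. For large $\tau$, we therefore meet only the walls of the vectors $x+se'$ with $x\in W$. Their equations are $(x,p)=s$.

Invariance under unipotent elements makes $p\mapsto\chi(y(p,\tau))$ periodic, so its gradient and Hessian have mean zero. The mean of $\sum_sB(x+se')\delta((x,p)-s)$ is $b(x)$. This proves (1). In (2), the derivative of $\chi$ along $e'$ is constant for large $\tau$. So the term $q(p)e'$ contributes only a scalar to the Hessian.
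\end{proof}

The equations $(x,p)=s$ also show that walls through $e'$ with independent directions in $W$ have a common point in $\cC'$.

\subsection{The fan is an arrangement}

From now on, $H$ has boundary rank $\delta\leq n-\kappa_1$. Every cone of its fan at a cusp then has dimension at least $n-\delta$.

\begin{proposition}\label{prop:straight}
At every cusp $e$, the function $\varphi$ has a nonnegative wall function.
\end{proposition}

\begin{proof}
Let $M'\subset M$ be the span of a cone of the fan, and let $Q$ be the polytope of that cone. We prove, by induction on $j=\dim M'$, that $\Delta_y$ is a translate of $Q$ for almost every $y\in\cC'=\cC\cap M'_\RR$.

Let $\chi$ be the indicator function of the set of such $y$. This set is a union of cones spanning $M'$, so $\chi$ can jump only across cones of dimension $j-1$. Let $M''\subset M'$ be the span of one of them. By induction, $\Delta_y$ is constant up to translation at almost all points of $M''$. The polytopes on the two sides of $M''$ are faces of $\Delta_y$. Hence the jump of $\chi$ is constant along the entire hyperplane $M''$.

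The gradient of $\chi$ therefore has the form in Lemma~\ref{lem:horosphere}(1), with $B$ odd. A congruence subgroup of $\Spin(M')$ acts through $\Gamma_e$ and fixes the directions of $Q$, so it preserves $\chi$. By Lemma~\ref{lem:fan}, the lattices $M''\cap\Lambda$ have bounded discriminant, so the $M''$ form finitely many orbits under this subgroup. Thus $B\in\sF(M')$.

Let $e'\in M'$ be isotropic. Lemma~\ref{lem:horosphere} gives $\sum b(x)x=0$ on the space $W$ of dimension $j-2$. Each hyperplane $M''$ is a union of cones. So an intersection of such hyperplanes that meets $\cC'$ has dimension at least $n-\delta$. The vectors $x\in W$ with $b(x)\neq0$ therefore span a space of dimension at most
\[
j-(n-\delta)\leq\dim W-\kappa_0 .
\]
Both conclusions hold for every $e'$, and hence for every rational translate of $B$. By strong approximation, they hold for its translates by $\Spin(M')(\Af)\supset\Spin(W)(\Af)$.

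Corollary~\ref{cor:independence} now gives $b=0$. Rational pairs are dense in $\mathcal L(M')$, so $\mathsf RB=0$, and Lemma~\ref{lem:radon}(1) gives $B=0$. Thus $\chi=1$ almost everywhere, which completes the induction.

For $j=n-1$, we find that $\varphi$ bends along entire hyperplanes, by a constant amount on each. So it has a wall function, which is nonnegative by concavity.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:structure}}

Let $A(\cdot,e)\geq0$ be the wall function at $e$. This defines a $\Gamma$-invariant function on the rational points of $\mathcal L(V)$. Strong approximation holds for $\Spin(V)$ and for the stabilizer of a pair $(x,e)$, which is an extension of an indefinite spin group by a unipotent group. So $A$ extends uniquely to a function on $\mathcal L(V)$ invariant under a compact open subgroup. It satisfies the support conditions of Lemma~\ref{lem:radon}(2), by Lemma~\ref{lem:fan} and the finiteness of the number of cusps.

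We first verify \eqref{eq:cavalieri}. Let $(e,e')$ be a rational frame spanning a plane $I$, and put $W=I^\perp/I$. Define
\[
A_{e,e'}(x)=\int_{\Af}A(x+se',e)\,ds,\qquad T_{e,e'}=\sum_{x\in W}A_{e,e'}(x)\,x\otimes x .
\]
The endomorphism $T_{e,e'}$ is positive semidefinite, and its image is spanned by the $x$ with $A_{e,e'}(x)\neq0$. Walls with independent directions meet in $\cC$, so its rank is at most $\delta<\dim W$.

Let $a_0$ be the coefficient function of $D_0$. The invariant function $\varphi_F$ has wall function $A-\mathsf Ra_0$. By Lemma~\ref{lem:horosphere}(2), $T_{e,e'}$ differs by a scalar from
\[
\sum_{x\in W}\Bigl(\iint a_0(x+se+s'e')\,ds\,ds'\Bigr)x\otimes x ,
\]
which is symmetric in $e$ and $e'$. Two singular positive semidefinite endomorphisms that differ by a scalar are equal. Thus $T_{e,e'}=T_{e',e}$.

By strong approximation, the same holds for the translates of $A$ by $\Spin(W)(\Af)$. Hence $A_{e,e'}-A_{e',e}$ satisfies the hypotheses of Corollary~\ref{cor:independence} with $l=2$, and it vanishes. This proves \eqref{eq:cavalieri} for rational frames, and density gives it in general.

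Lemma~\ref{lem:radon} provides an even rational function $a\in\sF(V)$ with $\mathsf Ra=A$. Shrink $\Gamma$ so that it preserves $a$, and put $D=\sum_{\pm x}a(x)\cD_x$.

Next we bound the depth of $D$. Suppose that it has a flat $U$ of rank $\delta+1$. The space $U^\perp$ contains a rational isotropic plane $I=\langle e,e'\rangle$. Let $x\in U$ satisfy $a(x)\neq0$. By Lemma~\ref{lem:radon}(1), $A$ is nonzero on some line in $x+I_f$. Since $A\geq0$, the integral $A_{e,e'}(x)$ of $a$ over $x+I_f$ is positive. Thus $U$ embeds in the image of $T_{e,e'}$, a contradiction.

Finally, choose an integer $k>0$ such that $D_1=k(D-D_0)$ is integral. At each cusp, $\varphi_{D_1}$ has the same wall function as the invariant function $k\varphi_F$. So $\varphi_{D_1}=k\varphi_F+(\varrho,\cdot)$ with $\varrho\in M$. By \eqref{eq:automorphy}, the function $\ee(-(\varrho,z))\Psi_{D_1}(z)$ transforms under $\Gamma_e$ by roots of unity. Since $\Gamma_e$ is finitely generated, a power of this function is invariant.

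By (a) and (b), these powers give local equations for multiples of $D_1$ at all boundary points of $\overline X$. Thus $D_1$ has $\QQ$-Cartier closure, and Theorem~\ref{thm:input}(1) shows that its class lies in $\QQ\lambda$. The class of $H-D_0=\operatorname{div}F$ also lies in $\QQ\lambda$. This proves the theorem. \qed

\section{Morphisms of orthogonal modular varieties}\label{sec:final}

We now prove Theorem~\ref{thm:main}. Suppose that $n$ is large and that $f$ is nonconstant, with image of dimension $d=n-\kappa$, where $\kappa\geq24\sqrt n$. After a finite linear projection, we may assume that $f$ maps to $\PP^d$. Put $\alpha=f^*\mathcal O(1)$.

By Proposition~\ref{prop:rank} and Theorem~\ref{thm:structure}, on a neat congruence cover we have
\[
\alpha=c\lambda+\sum_{x\in\cS}a(x)X_x
\]
for an arrangement $\cS$ of depth at most $d$. By Theorem~\ref{thm:volume}, $\cS$ and all its links have volume at most
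\[
u=\kappa^{-\kappa/8}\leq1/n .
\]

\subsection{Intersection numbers on flats}

For a flat $U$, put $c_U=c-\sum_{x\subset U}a(x)$. Here the sum is over all lines of $\cS$ in $U$. The linear form $(x,\cdot)$ is a section of $\lambda^{-1}$ on $\cD$ with divisor $\cD_x$, and it is $\Gamma_U$-invariant if $x\subset U$. Hence
\begin{equation}\label{eq:restriction}
\alpha|_{X_U}=c_U\lambda+\sum_{U'\succ U}(c_U-c_{U'})X_{U'} .
\end{equation}

Two very general sections of a very ample power of $\lambda$ have no common zero on the boundary of $\overline X$. They cut out an irreducible projective subvariety of codimension two in each $X_U$. Computing on these subvarieties, we define
\[
m_s(U)=\frac{\alpha^s\cdot\lambda^{\dim X_U-s}}{\lambda^{\dim X_U}},\qquad0\leq s\leq\dim X_U-2 .
\]
Since $\alpha$ is nef, the Khovanskii--Teissier inequalities \cite[\S1.6]{Laz04} give $0\leq m_s(U)\leq m_1(U)^s$. From \eqref{eq:restriction} we obtain
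\begin{equation}\label{eq:recursion}
m_{s+1}(U)=c_Um_s(U)+\sum_{U'\succ U}(c_U-c_{U'})\frac{\vol(U')}{\vol(U)}\,m_s(U').
\end{equation}

\begin{lemma}\label{lem:growth}
We have $c>0$, and $c_U\geq0$ for every flat $U$. If $d<s\leq\dim X_U-2$, then
\[
\vol(U)\,c_U^s\leq3n\sum_{U'\succ U}\vol(U')\,(c_{U'}-c_U)_+\,c_{U'}^{s-1}.
\]
\end{lemma}

\begin{proof}
For $s=0$, formula \eqref{eq:recursion} reads
\[
(1+v(\cS_U))\,c_U=m_1(U)+\sum_{U'\succ U}c_{U'}\frac{\vol(U')}{\vol(U)} .
\]
Descending induction on the rank gives $c_U\geq0$, and then $m_1(U)\leq(1+u)c_U$. Since $f$ is nonconstant, $m_1(0)>0$, so $c>0$. Since $u\leq1/n$, we also get $m_i(U)\leq3c_U^i$.

For $s>d$ we have $m_s(U)=0$. Iterating \eqref{eq:recursion} gives
\[
\vol(U)\,c_U^s=\sum_{U'\succ U}\vol(U')(c_{U'}-c_U)\sum_{i<s}c_U^{s-1-i}m_i(U').
\]
Discard the terms with $c_{U'}\leq c_U$. In the others, the inner sum is at most $3s\,c_{U'}^{s-1}$.
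\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Put $r=\lfloor\kappa/4\rfloor$ and $p=d+r$, and consider
\[
\Theta=\sum_{x\in\cS}\vol(x)\,(c_x-c)_+\,c_x^{p-1}.
\]
Lemma~\ref{lem:growth} gives $0<c^p\vol(0)\leq3n\Theta$. If $a(x)\geq0$, then $a(x)\leq c$, because $c_x\geq0$. If $a(x)<0$, then $|a(x)|^p\leq(c_x-c)c_x^{p-1}$. Consequently
\begin{equation}\label{eq:norm}
\sum_{x\in\cS}\vol(x)|a(x)|^p\leq uc^p\vol(0)+\Theta\leq4\Theta .
\end{equation}

Apply Lemma~\ref{lem:growth} successively to the flats of rank $j=1,\dots,r-1$, with $s=p-j$. This is allowed, since $d<p-j\leq n-j-2$. We obtain
\[
\Theta\leq(3n)^{r-1}\sum_{0=U_0\prec\dots\prec U_r}\vol(U_r)\,c_{U_r}^{p-r}\prod_{j=1}^r(c_{U_j}-c_{U_{j-1}})_+ .
\]
Put $w(U)=\sum_{x\subset U}|a(x)|$. For fixed $U_{j-1}$, distinct choices of $U_j$ add disjoint sets of lines. So the products, summed over all chains that end at $U$, total at most $w(U)^r$. Since $c_U\leq c+w(U)$, this gives
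\begin{equation}\label{eq:lower}
\Theta\leq(3n)^r2^p\sum_{\operatorname{rk}U=r}\vol(U)\bigl(c^p+w(U)^p\bigr).
\end{equation}

The flats of rank $r$ have total volume at most $u^r\vol(0)$. The terms $c^p$ therefore contribute at most $3nu^r\Theta$ to the sum.

To treat $w(U)$, list the numbers $|a(x)|$, $x\subset U$, as $a_1\geq a_2\geq\cdots$. Let $\cT_t\subset\cS$ be the subarrangement on which $|a|\geq t$. Since $\sum_ii^{-1-1/p}\leq p+1$,
\[
w(U)^p\leq(p+1)^p\max_i\,a_i^p\,i^{p+1}\leq(p+1)^p\int_0^\infty pt^{p-1}|U|_{\cT_t}^{\,p+1}\,dt .
\]
We have $p+1\leq(n+2)-r-3$, so Proposition~\ref{prop:moments} applies to each $\cT_t$. Integrating it over $t$ and using \eqref{eq:norm}, we find
\[
\sum_{\operatorname{rk}U=r}\vol(U)\,w(U)^p\leq4(p+1)^p(Cr)^{4n+8}u^{r-2}\,\Theta .
\]

Insert both bounds in \eqref{eq:lower} and divide by $\Theta>0$. For large $n$, the result is
\[
u^{-(r-2)}\leq n^{7n}.
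\]
On the other hand, $r-2\geq\kappa/5$ and $\log\kappa\geq\frac12\log n$. Hence
\[
\log u^{-(r-2)}=\frac{(r-2)\kappa\log\kappa}{8}\geq\frac{\kappa^2\log n}{80}>7n\log n,
\]
because $\kappa^2\geq576n$. This contradiction proves the theorem. \qed

\begin{thebibliography}{BLMM17}
\bibitem[AMRT]{AMRT} A. Ash, D. Mumford, M. Rapoport and Y.-S. Tai, \emph{Smooth compactifications of locally symmetric varieties}, 2nd ed., Cambridge University Press, 2010.
\bibitem[BLMM17]{BLMM17} N. Bergeron, Z. Li, J. Millson and C. Moeglin, \emph{The Noether--Lefschetz conjecture and generalizations}, Invent. Math. 208 (2017).
\bibitem[BF01]{BF01} J. H. Bruinier and E. Freitag, \emph{Local Borcherds products}, Ann. Inst. Fourier 51 (2001).
\bibitem[CE03]{CE03} H. Cohn and N. Elkies, \emph{New upper bounds on sphere packings I}, Ann. of Math. 157 (2003).
\bibitem[DEPRS]{DEPRS} D. Dadush, F. Eisenbrand, R. Pinchasi, T. Rothvoss and N. Singer, \emph{Excluding a line minor via design matrices and column bounds for the circuit imbalance measure}, arXiv preprint, 2025.
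\bibitem[GKM02]{GKM02} A. Gibney, S. Keel and I. Morrison, \emph{Towards the ample cone of $\overline M_{g,n}$}, J. Amer. Math. Soc. 15 (2002).
\bibitem[HLMY]{HLMY} C. Huang, Z. Li, M. K.-H. M\"uller and Z. Ye, \emph{The Picard group of the Baily--Borel compactification of the moduli space of quasi-polarized K3 surfaces and generalizations}, arXiv preprint.
\bibitem[Laz04]{Laz04} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.
\bibitem[LY26]{LY26} Z. Li and Z. Ye, \emph{Special cycles and Picard groups of Baily--Borel compactifications}, arXiv:2610.38187.
\bibitem[Loo03]{Loo03} E. Looijenga, \emph{Compactifications defined by arrangements II: locally symmetric varieties of type IV}, Duke Math. J. 119 (2003).
\bibitem[Mok87]{Mok87} N. Mok, \emph{Uniqueness theorems of Hermitian metrics of seminegative curvature on quotients of bounded symmetric domains}, Ann. of Math. 125 (1987).
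\bibitem[Mum77]{Mum77} D. Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. 42 (1977).
\bibitem[PY00]{PY00} C. Poor and D. S. Yuen, \emph{Linear dependence among Siegel modular forms}, Math. Ann. 318 (2000).
\bibitem[Rog55]{Rog55} C. A. Rogers, \emph{Mean values over the space of lattices}, Acta Math. 94 (1955).
\bibitem[Wan15]{Wan15} J. Wang, \emph{Radon inversion formulas over local fields}, arXiv:1503.04095.
\bibitem[Wei65]{Wei65} A. Weil, \emph{Sur la formule de Siegel dans la th\'eorie des groupes classiques}, Acta Math. 113 (1965).
\end{thebibliography}

\end{document}
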